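\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\varepsilon}
\newcommand\Nil{\operatorname{Nil}}
\newcommand\id{\operatorname{id}}
\newcommand\g{\mathfrak{g}}
\newcommand\h{\mathfrak{h}}
\newcommand\cc{\mathfrak{c}}
\newcommand\one{\mathbf{1}}

\begin{document}
\title[An inverse theorem with optimal dimension]{An inverse theorem for the Gowers $U^{s+1}[N]$-norm with optimal dimension}
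\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor, the dimension of the nilmanifolds needed in the inverse theorem for the Gowers $U^{s+1}[N]$-norm, for every $s \geq 2$. More precisely, we show that if $|f| \leq 1$ and $\|f\|_{U^{s+1}[N]} \geq \delta$, then $f$ has correlation at least $\exp(-O_s(\log^{s-1}(1/\delta)))$ with an $s$-step nilsequence of dimension $O_s(\log^{s-1}(1/\delta))$ and complexity $O_{s,\delta}(1)$, and that this dimension is best possible. The previous bounds for dimension and correlation had unspecified exponents in place of $s-1$. We also obtain a regularity lemma with polynomial dimension. The complexity is not quantified.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a sharp bound for the dimension of the nilmanifold in the inverse theorem of Green, Tao and Ziegler \cite{gtz}. We first recall what that theorem says.

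Write $[N] := \{1,\dots,N\}$ and $\Z_N := \Z/N\Z$. For $f : \Z_N \to \C$ and $k \geq 1$ the Gowers norm is defined by
\[ \|f\|_{U^k(\Z_N)}^{2^k} := \E_{x,h_1,\dots,h_k \in \Z_N} \Delta_{h_1}\cdots\Delta_{h_k} f(x), \qquad \Delta_h f(x) := f(x+h)\overline{f(x)}. \]
A function $f$ on $[N]$ is extended by zero to $\Z_{N'}$ for any $N' \geq 2^kN$, and one puts $\|f\|_{U^k[N]} := \|f\|_{U^k(\Z_{N'})}/\|1_{[N]}\|_{U^k(\Z_{N'})}$. Let $\Nil^s(d,M)$ be the set of nilsequences $n \mapsto F(g(n)\Gamma)$ in which $G/\Gamma$ is a filtered nilmanifold of degree at most $s$, dimension at most $d$ and complexity at most $M$, the sequence $g$ is polynomial, and $F$ is $1$-bounded with Lipschitz norm at most $M$. These terms are reviewed in \S\ref{notation-sec}.

\begin{theorem}[Green--Tao--Ziegler]\label{gtz-thm}
For $s \geq 1$ and $0 < \delta \leq 1/2$ there are $d, M, c > 0$ such that the following holds for all $N$. If $f : [N] \to \C$ is $1$-bounded and $\|f\|_{U^{s+1}[N]} \geq \delta$, then
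\begin{equation}\label{corr}
|\E_{n \in [N]} f(n)\overline{\psi(n)}| \geq c
\end{equation}
for some $\psi \in \Nil^s(d,M)$.
\end{theorem}

For fixed $\delta$ and large $N$, the class $\Nil^s(d,M)$ has $N^{O_s(d)}$ essentially different members, whatever the value of $M$ (Lemma \ref{net}). So it is $d$ that measures how many obstructions to uniformity there are.

\begin{question}
How small can $d$ be in Theorem \ref{gtz-thm}, and how large can $c$ then be?
\end{question}

Here is what was known.
\begin{enumerate}
\item For $s=1$, Fourier analysis gives $d=1$ and $c \gg \delta^2$. For $s=2$, Green and Tao \cite{gt-u3} obtained $d \leq \delta^{-O(1)}$. The proof in \cite{gtz} is qualitative.
\item Manners \cite{manners} obtained $d \leq \delta^{-O_s(1)}$ for all $s$, with $M$ and $1/c$ doubly exponential in $\delta^{-O_s(1)}$.
\item The best general bounds are those of Leng, Sah and Sawhney \cite{lss}, which followed the case $s=3$ due to Leng \cite{leng}. They are $d \leq \log^{O_s(1)}(1/\delta)$ and $M, 1/c \leq \exp(\log^{O_s(1)}(1/\delta))$ for small $\delta$, with unspecified exponents.
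\item For $s=2$, Raghavan's work \cite{raghavan} on the Freiman--Ruzsa theorem lowers the dimension to $\log^{1+o(1)}(1/\delta)$.
\item With no bound on $d$ or $M$, one can take $c$ polynomial in $\delta$; see Candela and Szegedy \cite{csz}.
\end{enumerate}
For recent progress in other groups see \cite{cgs,milicevic,u4}. Our main result is the following.

\begin{theorem}\label{mainthm}
For each $s \geq 2$ there is a constant $C_s$ such that Theorem \ref{gtz-thm} holds, for some $M = M(s,\delta)$, with either of the following choices:
\begin{enumerate}
\item $d = C_s\log^{s-1}(1/\delta)$ and $c = \exp(-C_s\log^{s-1}(1/\delta))$;
\item $d = \delta^{-C_s}$ and $c = \delta^{C_s}$.
\end{enumerate}
\end{theorem}

For the $U^3$-norm, part (i) gives logarithmic dimension together with polynomial correlation. The same bounds hold for the linear nilsequences $F(g^nx)$ used in \cite[Theorem 1.3]{gtz}; see Appendix \ref{lift-app}. The improvement over \cite{lss} is in $d$ and $c$. We prove no explicit bound for $M$, and for that parameter \cite{lss} remains the best result.

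The dimension in (i) is optimal. In fact no substantially smaller class of functions, nilsequences or not, supports an inverse theorem. Call a set of $1$-bounded functions on $[N]$ a \emph{$(\delta,c)$-test family} if every $1$-bounded $f$ with $\|f\|_{U^{s+1}[N]} \geq \delta$ obeys \eqref{corr} for some $\psi$ in the set.

\begin{theorem}\label{sharp}
Let $s \geq 2$, and let $\delta$ be sufficiently small in terms of $s$. With $c$ as in Theorem \ref{mainthm}\textup{(i)} and $N$ large in terms of $s,\delta$, there is a $(\delta,c)$-test family of size $N^{O_s(\log^{s-1}(1/\delta))}$. Conversely, for any fixed $c>0$ there are arbitrarily large $N$ for which every $(\delta,c)$-test family has size at least $N^{a}$, where $a \gg_s \log^{s-1}(1/\delta)$. In particular, Theorem \ref{gtz-thm} requires $d \gg_s \log^{s-1}(1/\delta)$, however $M$ and $c$ are chosen.
\end{theorem}

Part (ii) of Theorem \ref{mainthm} gives a regularity lemma with polynomial dimension. Iterating the theorem of \cite{lss} gives quasipolynomial dimension here.

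\begin{corollary}\label{reg-cor}
Let $s \geq 2$ and $0<\delta \leq 1/2$. For every $1$-bounded $f : [N] \to \C$ there is $\psi \in \Nil^s(\delta^{-O_s(1)}, O_{s,\delta}(1))$ with $\|f-\psi\|_{U^{s+1}[N]} \leq \delta$.
\end{corollary}

\section{Strategy of the proof}

We use the qualitative inverse theory as a black box, in the form of the periodic regularity and counting lemmas of Candela and Sisask \cite{csi}. This moves the problem to a nilmanifold of enormous dimension, and the task is to find small quotients of it. The other deep input is the weak polynomial Freiman--Ruzsa theorem over $\Z$ of Gowers, Green, Manners and Tao \cite{ggmt}. That theorem, like its predecessor \cite{manners-dim}, bounds the dimension of a large piece of a set of small doubling without bounding the size of a progression containing the piece. Theorem \ref{mainthm} is a higher-order statement of the same kind. The steps are as follows.

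\begin{enumerate}
\item (Lowering the degree) Multiplying $f$ by a few restrictions of its \emph{cube average} $h \mapsto \E_x \Delta_{h_1}\cdots\Delta_{h_k}f(x)$ to random lines turns a large $U^{k+1}$-norm into a large $U^k$-norm, at polynomial cost (\S\ref{lower-sec}). It then suffices to approximate cube averages.
\item (Building a bundle) A cube average is modelled by a function $B$ on a nilmanifold which is a torus bundle in $k$ different ways. Along every fibre, the Fourier coefficients of $B$ have absolute sum at most $1$ (\S\ref{bundle-sec}).
\item (Frequencies) The large frequencies of $B$ along one fibration lie in a real vector space and are approximately additive along each other fibration. On each of those fibres they therefore lie in a few subspaces of dimension $D = O(\log(1/\delta))$ (\S\ref{freq-sec}).
\item (Sampling) These subspaces can be assembled, one fibration at a time, into global subspaces of dimension $D^{k-1}$ (\S\ref{sample-sec}). This is the source of the exponent $s-1$.
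\item (Small quotients) The global subspaces define normal subgroups. The associated averaging operators commute, so the information from the $k$ fibrations can be combined (\S\ref{quot-sec}).
\end{enumerate}

Several ingredients are borrowed. Studying the frequencies of iterated derivatives, and the Cauchy--Schwarz argument in (iii), go back to Gowers \cite{gowers-4,gowers-k}; see also \cite{gm,manners}. The groups in (ii) are quotients of the Host--Kra cube groups \cite{hk}, and are close to the multilinearisation in \cite[Appendix E]{gtz}. The use of positivity in (i) is in the spirit of Lovett \cite{lovett}. The exchangeability argument in (iv) is familiar from Clarkson's work on random sampling \cite{clarkson}. The examples for the lower bound are many-dimensional versions of the locally quadratic example in \cite{gowers-4}.

\section{Basic notation}\label{notation-sec}

We write $e(x) := e^{2\pi ix}$. Implied constants may depend on $s$ and $k$; other dependencies are shown by subscripts.

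Nilpotent Lie groups are connected and simply connected, and gothic letters denote Lie algebras. A \emph{nilmanifold} is a quotient $X = H/\Lambda$ by a lattice; it carries a Haar probability measure $\mu$. A closed connected subgroup $K$ is \emph{rational} if $K \cap \Lambda$ is cocompact in $K$, or equivalently if its Lie algebra is spanned by elements of $\log\Lambda$. We use the following standard facts \cite[Chapter 5]{cg}. The lattice $\Lambda$ is Zariski dense. If $K$ is rational and normal, then the $K$-orbits in $X$ are the fibres of a projection to the nilmanifold $X/K := H/K\Lambda$. Each orbit $Z$ has a unique $K$-invariant probability measure $\mu_Z$, and these measures disintegrate $\mu$. If $K$ is also abelian, each orbit is a torus once an origin is chosen.

For such a normal $K$, let $\Pi_K$ be the operator of averaging over $K$-orbits. It is the orthogonal projection of $L^2(X)$ onto the $K$-invariant functions. By normality it commutes with the action of $H$, and hence
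\begin{equation}\label{commute}
\Pi_K\Pi_{K'} = \Pi_{K'}\Pi_K = \Pi_{KK'}.
\end{equation}

A \emph{filtered nilmanifold of degree at most $s$} is a nilmanifold $G/\Gamma$ with rational subgroups $G = G_0 = G_1 \supseteq G_2 \supseteq \cdots$ such that $[G_i,G_j] \subseteq G_{i+j}$ and $G_{s+1}$ is trivial. Its \emph{polynomial sequences} are the maps
\begin{equation}\label{poly}
g(n) = \exp\Big(\sum_{j=0}^s n^jX_j\Big), \qquad X_j \in \g_j,
\end{equation}
and they form a group. Complexity and Lipschitz norms are defined using Mal'cev bases, as in \cite{csi,gt-orbits}. We need only know that every filtered nilmanifold has finite complexity, and that up to isomorphism finitely many have complexity at most $M$. Passing to a product nilmanifold shows that a product of members of $\Nil^s(d,M)$ and $\Nil^s(d',M)$ lies in $\Nil^s(d+d',O_M(1))$. The same holds for any fixed $1$-bounded Lipschitz function of the two.

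For $k \geq 2$ and $0 < \eps \leq 1/2$ we will treat two sets of bounds in parallel:
\begin{equation}\label{bounds}
\text{(i)}\quad d,\ \log Q \ll \log^{k-1}(1/\eps); \qquad\qquad \text{(ii)}\quad d,\ Q \leq \eps^{-O(1)}.
\end{equation}
Each is unaffected if $\eps$ is replaced by $\eps^{O(1)}$, $d$ by $O(d)$, or $Q$ by $(Q/\eps)^{O(1)}$.

\section{The high-level argument}\label{overview-sec}

In this section we state two key results and deduce Theorem \ref{mainthm} from them. For $f : \Z_N \to [-1,1]$, define the \emph{cube average} $b_{f,k} : \Z_N^k \to [-1,1]$ by
\[ b_{f,k}(h) := \E_{x \in \Z_N}\prod_{\omega \in \{0,1\}^k} f(x+\omega\cdot h). \]
Thus $\E\, b_{f,k} = \|f\|_{U^k}^{2^k}$ and $\E\, b_{f,k}^2 = \|f\|_{U^{k+1}}^{2^{k+1}}$.

\begin{proposition}[Lowering the degree]\label{lowering}
Let $k \geq 1$, let $N>k$ be prime, and let $f : \Z_N \to [-1,1]$. Put $m := (k!)^{k-1}$ and $v := (1/k!,\dots,1/k!) \in \Z_N^k$. Choose $a_1,\dots,a_m \in \Z_N^k$ uniformly and independently, and set
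\[ f'(n) := f(n)\prod_{t=1}^m b_{f,k}(a_t+nv). \]
Then $\E\|f'\|_{U^k}^{2^k} \geq \big(\|f\|_{U^{k+1}}^{2^{k+1}}\big)^{2^km}$.
\end{proposition}

\begin{theorem}[Approximating cube averages]\label{approx}
Let $k \geq 2$ and $0<\eps\leq 1/2$. For either choice in \eqref{bounds} there are $d,Q$ obeying those bounds, and $M = O_\eps(1)$, with the following property. If $N$ is prime and $f : \Z_N \to [-1,1]$, then there is a finite sum $b' = \sum_t c_t\psi_t$ on $\Z_N^k$ with
\[ \E_h|b_{f,k}(h)-b'(h)| \leq \eps, \qquad \sum_t|c_t| \leq Q, \]
such that $n \mapsto \psi_t(a+nv)$ lies in $\Nil^k(d,M)$ for all $t$ and all $a,v \in \Z_N^k$.
\end{theorem}

For $k=1$ the same conclusion holds with $d=Q=1$, because $b_{f,1}(h) = \sum_\xi|\hat f(\xi)|^2e(\xi h/N)$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
The class $\Nil^s(d,M)$ is closed under conjugation. So we may replace $f$ by its real or imaginary part, at the cost of halving $\delta$. Extend $f$ by zero to $\Z_{N'}$, where $N'$ is a prime between $2^{s+1}N$ and $2^{s+2}N$. Then $\|f\|_{U^{s+1}(\Z_{N'})} \gg \delta$, and it suffices to find the correlation on $\Z_{N'}$.

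Put $f_s := f$. For $k = s,\dots,1$ in turn, obtain $f_{k-1}$ from $f_k$ by Proposition \ref{lowering}, using new random points each time. By Jensen's inequality,
\[ \E\,|\E_nf_0(n)| \geq \E\|f_0\|_{U^1}^2 \geq \eta \]
for some $\eta = \delta^{O(1)}$. List the random points in order as $a_1,\dots,a_J$, so that $J = O(1)$. Then $f_0 = fw_1\cdots w_J$, where $w_j(n) = b_j(a_j+nv_j)$ and $b_j$ is a cube average of order at most $s$ determined by $a_1,\dots,a_{j-1}$.

Let $b'_j$, also determined by $a_1,\dots,a_{j-1}$, be the approximant to $b_j$ with $\eps := \eta/4J$. Put $w'_j(n) := b'_j(a_j+nv_j)$. For fixed $n$, the point $a_j+nv_j$ is uniform given $a_1,\dots,a_{j-1}$. So the conditional expectations of $|w'_j(n)-w_j(n)|$ and $|w'_j(n)|$ are at most $\eps$ and $1+\eps$ respectively. From the identity
\[ \prod_jw'_j - \prod_jw_j = \sum_j w'_1\cdots w'_{j-1}(w'_j-w_j)w_{j+1}\cdots w_J \]
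we obtain, for every $n$,
\[ \E\Big|\prod_jw'_j(n)-\prod_jw_j(n)\Big| \leq \sum_{j=1}^J(1+\eps)^{j-1}\eps \leq \eta/2. \]
Hence $|\E_nf(n)w'_1(n)\cdots w'_J(n)| \geq \eta/2$ for some choice of the points. Expanding each $w'_j$, we find that $f$ has correlation at least $\eta/2Q^J$ with a member of $\Nil^s(Jd,O_\delta(1))$, where $d,Q$ obey \eqref{bounds} with $k=s$. The two choices in \eqref{bounds} give the two parts of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reg-cor}]
Start with $\psi=0$. If $\|f-\psi\|_{U^{s+1}[N]} > \delta$, apply Theorem \ref{mainthm}(ii) to $(f-\psi)/2$. This gives $\phi \in \Nil^s(\delta^{-O(1)},O_\delta(1))$ with $\operatorname{Re}\E(f-\psi)\overline{\phi} \geq c$, where $c = \delta^{O(1)}$. Replace $\psi$ by the nearest-point projection of $\psi+c\phi$ onto the unit disc. This lowers $\E|f-\psi|^2$ by at least $c^2$, so the process stops within $c^{-2}$ steps.
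\end{proof}

\section{Lowering the degree}\label{lower-sec}

Our aim here is to prove Proposition \ref{lowering}. Let $\mathcal P$ be the set of functions $\Z_N^k \to [-1,1]$ which have non-negative Fourier coefficients in each variable when the others are held fixed. This set is closed under averages, products, and dilation of a variable by a unit. It contains every cube average, since a cube average is an autocorrelation in each variable.

\begin{lemma}\label{dilate}
If $\beta,\gamma \in \mathcal P$, $t \in [k]$, and $q$ is a positive integer prime to $N$, then
\[ 0 \leq \E_y\beta(y_1,\dots,qy_t,\dots,y_k)\gamma(y) \leq \big(\E_y\beta(y)^q\gamma(y)\big)^{1/q}. \]
\end{lemma}

\begin{proof}
Fix the variables other than $y_t$ and take Fourier transforms in $y_t$. The first average over $y_t$ is $\sum_\xi\hat\beta(\xi)\hat\gamma(q\xi) \geq 0$. Discarding non-negative terms, the second is at least $\sum_\xi\hat\beta(\xi)^q\hat\gamma(q\xi)$. The sum $\sum_\xi\hat\gamma(q\xi)$ is a value of $\gamma$, hence at most $1$. By Jensen's inequality, the second average is therefore at least the $q$th power of the first. Now average over the other variables and use Jensen's inequality again.
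\end{proof}

\begin{proof}[Proof of Proposition \ref{lowering}]
Write $b := b_{f,k}$, $\eta := \E b^2$, $\one := (1,\dots,1)$ and
\[ \beta(y) := \E_{a \in \Z_N^k}\prod_{\omega\in\{0,1\}^k}b(a+(\omega\cdot y)\one). \]
This is the mean of the cube averages of the functions $n \mapsto b(a+n\one)$, so $\beta \in \mathcal P$. We have
\[ \eta = \E_{x,h}f(x)b(h)\prod_{t=1}^ku_t(x,h), \qquad u_t(x,h) := \prod_{|\omega|=t}f(x+\omega\cdot h), \]
where $|\omega| = \omega_1+\dots+\omega_k$. The function $u_t$ is invariant under translation by $(-t,\one)$. One application of the Cauchy--Schwarz inequality in each of these $k$ directions removes the $u_t$, and gives
\[ \eta^{2^k} \leq \E_{x,h,y}\prod_\omega f\Big(x-\sum_t t\omega_ty_t\Big)\,b(h+(\omega\cdot y)\one) = \E_y\,b(y_1,2y_2,\dots,ky_k)\beta(y). \]
Here we used that $b$ is even in each variable. Put $q_t := k!/t$, so that $q_1\cdots q_k = m$. Replace $y_t$ by $q_ty_t$, and then apply Lemma \ref{dilate} in each variable in turn with $\gamma(y) := b(k!y)$. This yields
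\[ \eta^{2^km} \leq \big(\E_y\,b(k!y)\beta(q_1y_1,\dots,q_ky_k)\big)^m \leq \E_y\,b(k!y)\beta(y)^m. \]
On the other hand, expanding the norm and averaging first over the $a_t$, we see that $\E\|f'\|_{U^k}^{2^k} = \E_y\,b(y)\beta(y/k!)^m$. This equals the right-hand side above.
\end{proof}

\section{Building a multiple torus bundle}\label{bundle-sec}

We now reduce Theorem \ref{approx} to a statement about functions on nilmanifolds.

\begin{definition}
A \emph{$k$-fold torus bundle} is a nilmanifold $X = H/\Lambda$ together with rational normal abelian subgroups $H_1,\dots,H_k$ whose product is $H$. A continuous function $B : X \to \C$ is \emph{separately Wiener} if, for each $i$ and each $H_i$-orbit $T$, the Fourier coefficients of $B|_T$ have absolute sum at most $1$.
\end{definition}

\begin{theorem}[Small quotients]\label{quotients}
Let $k \geq 2$ and $0<\eps\leq 1/2$. For either choice in \eqref{bounds} there are $d,Q$ obeying those bounds with the following property. If $B$ is separately Wiener on a $k$-fold torus bundle $X = H/\Lambda$, then there is a finite sum $B' = \sum_tc_tF_t$ with $\|B-B'\|_{L^1(X)} \leq \eps$ and $\sum_t|c_t| \leq Q$. Here each $F_t$ is a $1$-bounded Lipschitz function on $X/K_t$, for some rational normal subgroup $K_t$ with $\dim H/K_t \leq d$.
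\end{theorem}

The bounds do not depend on $X$. We prove this theorem in \S\S\ref{freq-sec}--\ref{quot-sec}.

Let $G/\Gamma$ be a filtered nilmanifold. For $S \subseteq [k]$ and $\omega \in \{0,1\}^k$ write $\omega_S := \prod_{i\in S}\omega_i$. For $j \geq 0$, let $\cc_j = \cc_j^{[k]}$ be the space of maps
\[ \omega \mapsto \sum_{S\subseteq[k]}\omega_SX_S, \qquad X_S \in \g_{|S|+j}. \]
Since $\omega_S\omega_{S'} = \omega_{S\cup S'}$, we have $[\cc_j,\cc_{j'}] \subseteq \cc_{j+j'}$. So the groups $C_j = C_j^{[k]} := \exp\cc_j$ are rational subgroups of $G^{\{0,1\}^k}$, and are normal in $C_0$. The \emph{cube nilmanifold} $Y^{[k]}$ is the image of $C_0$ in $(G/\Gamma)^{\{0,1\}^k}$. Separating the faces $\omega_k=0$ and $\omega_k=1$ gives
\begin{equation}\label{split}
\cc_j^{[k]} = \{(y,y') : y \in \cc_j^{[k-1]},\ y'-y \in \cc_{j+1}^{[k-1]}\}.
\end{equation}

Put $H := C_0/C_1$ and $X := Y^{[k]}/C_1 = H/\Lambda$, and let $\pi : Y^{[k]} \to X$ be the projection. As $\g_0=\g_1$, we have
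\[ \h = \bigoplus_{S \neq \emptyset}\h^S, \qquad \h^S := \omega_S\,(\g_{|S|}/\g_{|S|+1}). \]
The bracket $[\h^S,\h^{S'}]$ lies in $\h^{S\cup S'}$, and it vanishes if $S$ meets $S'$. Therefore the spaces $\h_i := \bigoplus_{S \ni i}\h^S$ are rational abelian ideals, and they make $X$ a $k$-fold torus bundle. We also give $X$ the filtration of degree at most $k$ whose $j$th term is $\bigoplus_{|S|\geq j}\h^S$. Its quotients inherit this filtration.

Given a continuous $F : G/\Gamma \to [-1,1]$, put $\Phi(y) := \prod_\omega F(y_\omega)$ on $Y^{[k]}$. Define the continuous function $B$ on $X$ by $B\circ\pi = \Pi_{C_1}\Phi$.

\begin{lemma}\label{wiener}
$B$ is separately Wiener.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider an $H_k$-orbit $T$. Write $A := C_1^{[k-1]}$. By \eqref{split}, the preimage of $H_k$ in $C_0$ is $A \times A$, the diagonal of $A\times A$ lies in $C_1$, and the two faces of a point of $Y^{[k]}$ lie in the same $A$-orbit. Hence $\pi^{-1}(T) = Z\times Z$ for some $A$-orbit $Z \subseteq Y^{[k-1]}$. On this set $\Phi(z,z') = \Phi'(z)\Phi'(z')$, with $\Phi'$ real and $1$-bounded.

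Fix $z_0 \in Z$ and take $\pi(z_0,z_0)$ as the origin of $T$. A character of $T$ lifts to a character of $A\times A$ that is trivial on the diagonal. So its pullback to $Z\times Z$ is $\overline{\chi(z)}\chi(z')$, where $a \mapsto \chi(az_0)$ is a character of $A$. Distinct characters of $T$ give distinct characters of $A$, so the functions $\chi$ are orthonormal in $L^2(Z)$. The corresponding Fourier coefficient of $B|_T$ is $|\langle\Phi',\chi\rangle|^2$, and the claim follows from Bessel's inequality.
\end{proof}

We quote the following result.

\begin{theorem}[Periodic regularity and counting \cite{csi}]\label{regularity}
Let $k \geq 1$ and $\eps>0$, and let $\mathcal F : \R^+ \to \R^+$ be increasing. There is $M_0$ such that the following holds for every prime $N \geq M_0$ and every $f : \Z_N \to [-1,1]$. There are an integer $M \leq M_0$, a filtered nilmanifold $G/\Gamma$ of degree at most $k$ and complexity at most $M$, a function $F : G/\Gamma \to [-1,1]$ of Lipschitz norm at most $M$, and a polynomial sequence $g$ with $g(n+N)\Gamma = g(n)\Gamma$ for all $n$, such that $\|f-F(g(\cdot)\Gamma)\|_{U^{k+1}} \leq \eps$ and
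\begin{equation}\label{count}
\Big|\E_{x\in\Z_N,\,h\in\Z_N^{k+1}}\Psi\big((g(x+\omega\cdot h)\Gamma)_\omega\big) - \int_{Y^{[k+1]}}\Psi\Big| \leq \frac{1}{\mathcal F(M)}
\end{equation}
for all $\Psi$ on $(G/\Gamma)^{\{0,1\}^{k+1}}$ of Lipschitz norm at most $1$.
\end{theorem}

To obtain this form, apply \cite[Theorem 5.1]{csi} to $(1+f)/2$. This gives a highly irrational periodic nilsequence and two bounded errors, small in $L^2$ and in $U^{k+1}$ respectively, and hence both small in $U^{k+1}$. After rescaling, $F$ may be truncated to $[-1,1]$. Then \eqref{count} is \cite[Theorem 4.1]{csi} for the forms $x+\omega\cdot h$, whose Leibman nilmanifold is $Y^{[k+1]}$.\footnote{The underlying counting lemma of \cite{gt-reg} requires, in its corrected version, a flag condition on the forms. This holds for translation-invariant systems such as ours.}

\begin{proof}[Proof of Theorem \ref{approx} assuming Theorem \ref{quotients}]
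It suffices to achieve error $O(\eps)$. For each $M$, the Arzel\`a--Ascoli theorem gives a finite list of pairs $(G/\Gamma,F)$ such that every $F$ allowed by Theorem \ref{regularity} for this $M$ is uniformly within $\eps$ of a listed one. For each listed pair construct $X,\Phi,B$ as above, and let $B' = \sum_t c_tF_t$ be given by Lemma \ref{wiener} and Theorem \ref{quotients}. On $Y^{[k+1]} \subseteq Y^{[k]}\times Y^{[k]}$ consider the continuous functions
\[ \Psi_1(y,y') := (\Phi-B\circ\pi)(y)\,(\Phi-B\circ\pi)(y'), \qquad \Psi_2(y,y') := |B-B'|(\pi(y)). \]
By \eqref{split}, Haar measure on $Y^{[k+1]}$ is invariant under $\{\id\}\times C_1$, and its first marginal is Haar measure on $Y^{[k]}$. So $\int\Psi_1 = 0$ and $\int\Psi_2 \leq \eps$. Approximating by Lipschitz functions, choose $\mathcal F(M)$ so large that \eqref{count} forces an error of at most $\eps^2$ for each of these finitely many functions.

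Apply Theorem \ref{regularity} with this $\mathcal F$. If $N<M_0$ we take $b' := b_{f,k}$, because every $1$-bounded $N$-periodic sequence lies in $\Nil^1(1,O_N(1))$. Otherwise we obtain a listed pair and a sequence $g$ such that $f_1 := F(g(\cdot)\Gamma)$ obeys $\|f-f_1\|_{U^{k+1}} \leq 2\eps$. By the Gowers--Cauchy--Schwarz inequality, the function $h \mapsto \E_x\prod_\omega f_\omega(x+\omega\cdot h)$ has $L^2$-norm at most $\prod_\omega\|f_\omega\|_{U^{k+1}}$. Telescoping therefore gives
\begin{equation}\label{close}
\E|b_{f,k}-b_{f_1,k}| \leq 2^{k+1}\eps.
\end{equation}

Write $g$ as in \eqref{poly}. View $(x+\omega\cdot h)^j$ as a multilinear polynomial in $\omega \in \{0,1\}^k$. The coefficient of $\omega_S$ vanishes if $|S|>j$, and equals $j!\prod_{i\in S}h_i$ if $|S|=j$. Hence $(g(x+\omega\cdot h))_\omega$ lies in $C_0$, and its image in $H$ is
\[ p(h) := \exp\Big(\sum_{S\neq\emptyset}|S|!\,\Big(\prod_{i\in S}h_i\Big)\omega_SX_{|S|}\Big), \]
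which does not depend on $x$. By periodicity, $p(h)\Lambda$ depends only on $h$ modulo $N$. Also $n \mapsto p(a+nv)$ is a polynomial sequence for all $a,v \in \Z^k$. The estimates for $\Psi_1$ and $\Psi_2$ now read
\[ \E_h\big(b_{f_1,k}(h)-B(p(h)\Lambda)\big)^2 \leq \eps^2, \qquad \E_h|B-B'|(p(h)\Lambda) \leq 2\eps. \]
Together with \eqref{close}, these show that we may take $\psi_t(h) := F_t(p(h)\Lambda)$. The pairs $(X/K_t,F_t)$ come from a finite list depending only on $k$ and $\eps$, so they have complexity $O_\eps(1)$.
\end{proof}

\section{Frequencies and Gowers's Cauchy--Schwarz argument}\label{freq-sec}

Let $X,B,\eps$ be as in Theorem \ref{quotients}, fix $i \in [k]$, and let $V$ be the real dual space of $\h_i$. The group $H$ acts on $V$ by $g\cdot\lambda := \lambda\circ\operatorname{Ad}(g^{-1})$. Let $V_\Z \subseteq V$ be the lattice dual to $\log(H_i\cap\Lambda)$. For $x = g\Lambda$, Fourier expansion on the orbit $H_ix$ gives
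\begin{equation}\label{fourier}
B(\exp(v)x) = \sum_{\nu \in g\cdot V_\Z}c(x,\nu)e(\nu(v)) \quad (v \in \h_i), \qquad \sum_\nu|c(x,\nu)| \leq 1.
\end{equation}
We set $c(x,\nu) := 0$ for all other $\nu \in V$. Note that
\begin{equation}\label{equivariant}
c(\exp(v)x,\nu) = e(\nu(v))\,c(x,\nu).
\end{equation}
By a \emph{selection} we mean an $H_i$-invariant Borel set $E \subseteq X$ with an $H_i$-invariant Borel map $\nu : E \to V$ such that $|c(x,\nu(x))| \geq \eps$ on $E$.

\begin{lemma}[Frequencies on one fibre]\label{fibre}
Let $(E,\nu)$ be a selection, let $j \neq i$, and let $Z$ be an $H_iH_j$-orbit with $\mu_Z(E) \geq \eps^2$. Then there is a subspace $W \subseteq V$ of dimension $O(\log(1/\eps))$ with $\mu_Z\{x \in E : \nu(x) \in W\} \geq \eps^{O(1)}$.
\end{lemma}

\begin{proof}
Put $u(x) := c(x,\nu(x))$ on $E$ and $u := 0$ elsewhere. On each $H_i$-orbit in $E$ this is a single term of the Fourier series of $B$. So $\int B\overline{u}\,d\mu_Z = \int|u|^2d\mu_Z \geq \eps^4$. On each $H_j$-orbit $T$, the Wiener property gives
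\[ \Big|\int B\overline{u}\,d\mu_T\Big|^4 \leq \sum_{\xi\in\hat T}|\widehat{u|_T}(\xi)|^4 = \E_{x,a,b\in T}\,u(x)\overline{u(x+a)u(x+b)}u(x+a+b). \]
Choose $T \subseteq Z$ at random according to $\mu_Z$, and then a random parallelogram $(x_0,x_1,x_2,x_3) = (x,x+a,x+b,x+a+b)$ in $T$. By H\"older's inequality,
\[ \E\,u(x_0)\overline{u(x_1)u(x_2)}u(x_3) \geq \eps^{16}. \]

As $H_j$ is normal, each element $\exp(v)$ of $H_i$ maps $H_j$-orbits affinely onto $H_j$-orbits. It also preserves $\mu_Z$. So applying it to all four points preserves the law of the parallelogram. By \eqref{equivariant}, doing so multiplies the integrand by $e(\theta(v))$, where
\[ \theta := \nu(x_0)-\nu(x_1)-\nu(x_2)+\nu(x_3). \]
Average $v$ over larger and larger boxes in $\h_i$. By dominated convergence only the event $\theta=0$ contributes. Since $|u| \leq 1$, the probability that all four points lie in $E$ and $\theta=0$ is at least $\eps^{16}$.

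Fix an orbit $T$ on which this bound still holds. Lemma \ref{torus} gives a subspace $W$ of the required dimension with $\mu_T\{x\in E : \nu(x)\in W\} \geq \eps^{O(1)}$. Finally, $\mu_T$ and $\mu_Z$ agree on $H_i$-invariant Borel sets, since both project to the $H_j$-invariant probability measure on the image of $Z$ in $X/H_i$.
\end{proof}

\section{The sampling argument}\label{sample-sec}

The next lemma turns bounds for dimensions along fibres into a global bound. It uses no additive structure.

\begin{lemma}\label{sampling}
Let $X = H/\Lambda$ be a nilmanifold, and let $K_1,\dots,K_m$ be rational normal subgroups whose product is $H$. Let $D \geq 1$ be an integer and $0<\tau\leq 1/2$. Let $\nu$ be a Borel map from a Borel set $E \subseteq X$ to a finite-dimensional real vector space $V$. Suppose that for each $j$ there is a $K_j$-invariant Borel map $U_j$ from $X$ to the subspaces of $V$ of dimension at most $D$, with $\nu(x) \in U_j(x)$ on $E$. Then each of the following holds after deleting from $E$ a set of measure at most $m\tau$.
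\begin{enumerate}
\item The values of $\nu$ lie in a union of $\exp(O_m(D^{m-1}\log(1/\tau)))$ subspaces of dimension at most $D^m$.
\item The values of $\nu$ lie in one subspace of dimension $(D/\tau)^{O_m(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given positive integers $n_2,\dots,n_m$, define random subspaces $W_j(x)$ by
\[ W_1(x) := U_1(x), \qquad W_j(x) := W_{j-1}(x_1)+\dots+W_{j-1}(x_{n_j}). \]
Here $x_1,\dots,x_{n_j}$ are independent uniform points of the orbit $K_jx$, and the summands are sampled independently given these points. Clearly $\dim W_m(x) \leq Dn_2\cdots n_m$.

We claim that the law of $W_j(x)$ depends only on the orbit $L_jx$, where $L_j := K_1\cdots K_j$. This is true for $j=1$. If it is true for $j-1$, then only the images of the $x_t$ in $X/L_{j-1}$ matter. These are independent and uniform on a $K_j$-orbit, namely the image of $L_jx$, and the claim follows. In particular, the law of $W := W_m(x)$ does not depend on $x$. For $x \in E$ put
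\[ q_j(x) := \mathbb P\big(\nu(x) \in W_j(x)\big), \]
so that $q_1 = 1$.

For (i), take every $n_j$ equal to $D$. Define
\[ p_1 := 1, \qquad p_j := \frac{(\tau p_{j-1})^D}{D+1}, \qquad E_j := \{x \in E : q_j(x) \geq p_j\}. \]
We show that $A := E_{j-1}\setminus E_j$ has measure at most $\tau$ in every $K_j$-orbit $Z$. Suppose not, and sample $D+1$ independent uniform points of $A\cap Z$. Their $\nu$-values lie in a space of dimension at most $D$, so one is in the span of the others. By symmetry, the first is in the span of the others with probability at least $1/(D+1)$. Hence there is $x \in A\cap Z$ such that independent uniform points $x_1,\dots,x_D$ of $Z$ satisfy
\[ \mathbb P\big(x_1,\dots,x_D \in A,\ \nu(x) \in \operatorname{span}(\nu(x_1),\dots,\nu(x_D))\big) \geq \frac{\tau^D}{D+1}. \]
As $A \subseteq E_{j-1}$, this gives $q_j(x) \geq p_j$, contradicting $x \notin E_j$.

Thus $\mu(E\setminus E_m) \leq (m-1)\tau$. Take $\lceil p_m^{-1}\log(1/\tau)\rceil$ independent copies of $W$. For $x \in E_m$, the probability that none contains $\nu(x)$ is at most $\tau$. So some outcome covers all of $E$ except a set of measure $m\tau$. Since $\log(1/p_m) \ll_m D^{m-1}\log(1/\tau)$, this proves (i).

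For (ii), put $\phi_j := \int_E(1-q_j)\,d\mu$, so that $\phi_1=0$. Let $x_0 \in X$ be uniform, and let $x_1,\dots,x_{n_j}$ be the points used to form $W_j(x_0)$. These $n_j+1$ points are exchangeable, and each is uniform in $X$. Among those that lie in $E$, at most $D$ have a $\nu$-value outside the span of the $\nu$-values of the rest. If $x_0 \in E$ and $\nu(x_0) \notin W_j(x_0)$, then either $x_0$ is one of these exceptional points, or some $x_t \in E$ with $t \geq 1$ has $\nu(x_t) \notin W_{j-1}(x_t)$. Therefore
\[ \phi_j \leq \frac{D}{n_j+1}+n_j\phi_{j-1}. \]
Choose $n_j := \lceil Dn_{j+1}\cdots n_m/\tau\rceil$ for $j = m,\dots,2$ in turn. Then $\phi_m \leq (m-1)\tau$, and some outcome of $W$ proves (ii).
\end{proof}

\section{Obtaining small quotients}\label{quot-sec}

We now finish the proof of Theorem \ref{quotients}, and with it that of Theorem \ref{mainthm}. We keep the notation of \S\ref{freq-sec}.

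\begin{proposition}\label{cover}
For either choice in \eqref{bounds} there are $d,Q$ obeying those bounds, and $H$-invariant subspaces $V_1,\dots,V_Q \subseteq V$ of dimension at most $d$, each spanned by elements of $V_\Z$, such that
\begin{equation}\label{tail}
\int_X\sum_{\nu\notin V_1\cup\dots\cup V_Q}|c(x,\nu)|^2\,d\mu(x) \ll \eps.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{fourier}, the terms with $|c(x,\nu)|<\eps$ contribute at most $\eps$, and for each $x$ at most $1/\eps$ frequencies remain. The set of these frequencies is $H_i$-invariant by \eqref{equivariant}. Listing them in lexicographic order divides them among at most $1/\eps$ selections.

Take one such selection and one $j \neq i$. On each $H_iH_j$-orbit $Z$, apply Lemma \ref{fibre} repeatedly to the part of the selection not yet covered. After $\eps^{-O(1)}$ steps we have a list of subspaces, of dimension at most $D = O(\log(1/\eps))$, which contain $\nu(x)$ outside a set of $\mu_Z$-measure at most $\eps^2$. This condition on the pair consisting of $Z$ and the list is Borel. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{kechris}, we may take the list to be a Borel function of $Z$ after discarding a null set.

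Do this for every $j \neq i$, and classify the points $x$ by the position of the first subspace containing $\nu(x)$ in each of the $k-1$ lists. Summing over all selections, we discard sets of total measure at most $k\eps$. We are left with $R \leq \eps^{-O(1)}$ pairs $(E,\nu)$, each satisfying the hypotheses of Lemma \ref{sampling} for the $m=k-1$ groups $H_iH_j$. Apply that lemma to each pair with $\tau := \eps/R$. As $|c| \leq 1$, we obtain subspaces $W_1,\dots,W_Q$ for which \eqref{tail} holds. Since $D$ and $\log(1/\tau)$ are both $O(\log(1/\eps))$, the two parts of the lemma give the two choices in \eqref{bounds}.

It remains to make these subspaces rational and invariant. Let $V_t \subseteq W_t$ be the span of those $\lambda \in V_\Z$ with $H\cdot\lambda \subseteq W_t$. This set of $\lambda$ is $\Lambda$-invariant. So $V_t$ is $\Lambda$-invariant, and hence $H$-invariant by Zariski density. For each of the countably many other $\lambda \in V_\Z$, the set $\{g : g\cdot\lambda \in W_t\}$ is a proper algebraic subset of $H$, and so is null. Thus for almost every $x = g\Lambda$, all frequencies in $(g\cdot V_\Z)\cap W_t$ lie in $V_t$. Replacing $W_t$ by $V_t$ therefore leaves \eqref{tail} unchanged.
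\end{proof}

\begin{proof}[Proof of Theorem \ref{quotients}]
Apply Proposition \ref{cover} for each $i \in [k]$. Let $K_{i,t} \subseteq H_i$ be the exponential of the annihilator of $V_t$. This is a rational normal subgroup of $H$ with $\dim H_i/K_{i,t} \leq d$. In a Fourier expansion along $H_i$, the operator $\Pi_{K_{i,t}}$ keeps exactly the terms with $\nu \in V_t$. By \eqref{commute}, the operators
\[ P_i := I-\prod_{t=1}^Q(I-\Pi_{K_{i,t}}) = \sum_{t=1}^Q\Pi_{K_{i,t}}\prod_{t'<t}(I-\Pi_{K_{i,t'}}) \]
are orthogonal projections. By \eqref{tail} and Parseval's identity, $\|B-P_iB\|_2 \ll \eps^{1/2}$. Hence
\[ \|B-P_1\cdots P_kB\|_2 \ll \eps^{1/2}. \]

Expanding, $P_1\cdots P_kB$ is a sum of $Q^k$ functions of $L^2$-norm at most $1$. By \eqref{commute}, each is invariant under a group $K = K_{1,t_1}\cdots K_{k,t_k}$. As $\h = \h_1+\dots+\h_k$, we have $\dim H/K \leq kd$. Truncating such a function at height $Q^k/\eps$ changes it by at most $\eps/Q^k$ in $L^1$. With the same error again, we may replace it by a Lipschitz function on $X/K$ obeying the same bound. We obtain a sum $B'$ of the required form with $\|B-B'\|_1 \ll \eps^{1/2}$ and $\sum_t|c_t| \leq Q^{2k}/\eps$. The theorem follows on replacing $\eps$ by a suitable power of itself.
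\end{proof}

\section{The lower bound}\label{sharp-sec}

In this last section we prove Theorem \ref{sharp}. We begin by counting nilsequences.

\begin{lemma}\label{net}
For $\gamma>0$, the restrictions to $[N]$ of the members of $\Nil^s(d,M)$ have a $\gamma$-net, in the uniform norm, of size $O_{M,\gamma}(N^{s(s+1)d})$.
\end{lemma}

\begin{proof}
By finiteness and the Arzel\`a--Ascoli theorem we may fix $G/\Gamma$ and $F$. The $\Gamma$-valued polynomial sequences are cocompact among all polynomial sequences \cite[Lemma C.1]{gtz}. So we may assume that the coefficients in \eqref{poly} lie in a fixed bounded subset of $\g^{s+1}$. For two such sequences, $\log(g(n)g'(n)^{-1})$ is a polynomial in $n$ of degree at most $s$. Its coefficients are polynomials in those of $g$ and $g'$, and vanish when $g=g'$. Hence if the coefficients of $g$ and $g'$ differ by at most $\gamma'N^{-s}$, with $\gamma'$ small enough in terms of $M$ and $\gamma$, then the two nilsequences differ by at most $\gamma/2$ on $[N]$. There are at most $(s+1)d$ real coefficients, and the claim follows.
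\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
If Theorem \ref{gtz-thm} holds with parameters $d,M,c$, then Lemma \ref{net} gives a $(\delta,c/2)$-test family of size $O_{M,c}(N^{s(s+1)d})$. So the first assertion follows from Theorem \ref{mainthm}(i), after enlarging $C_s$, and the last follows from the second.

For the second, let $r \geq s$, let $p$ be a large prime, and put $N := (2p)^r$. Embed $\{0,\dots,p-1\}^r$ in $[N]$ by $n(t) := 1+\sum_{i=1}^rt_i(2p)^{i-1}$. For each of the $p^{\binom{r}{s}}$ polynomials
\[ P(t) = \sum_{S\subseteq[r],\,|S|=s}a_S\prod_{i\in S}t_i, \qquad a_S \in \Z_p, \]
set $f_P(n(t)) := e(P(t)/p)$, and let $f_P$ vanish elsewhere.

No carries occur when two of the digit vectors are added, so $t \mapsto n(t)$ is a Freiman isomorphism. Thus the $(s+1)$-dimensional cubes in the support of $f_P$ correspond to the cubes in $\{0,\dots,p-1\}^r$. There are at least $(p/(2s+2))^{(s+2)r}$ of these, and each contributes $1$ to the sum defining the norm, since $\deg P \leq s$. There are at most $N^{s+2}$ cubes in $[N]$. Therefore
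\[ \|f_P\|_{U^{s+1}[N]}^{2^{s+1}} \geq (4s+4)^{-(s+2)r}. \]
For small $\delta$ we may thus choose $r \geq s$ with $r \gg \log(1/\delta)$ so that every $f_P$ has norm at least $\delta$.

If $P \neq P'$, choose a variable $t_i$ occurring in $P-P'$. The sum of $e((P-P')(t)/p)$ over $t_i$ vanishes unless the coefficient of $t_i$ does. This coefficient is a non-zero polynomial of degree $s-1$ in the other variables, so $|\E f_P\overline{f_{P'}}| \leq s/p$ by the Schwartz--Zippel lemma. If a $1$-bounded function has correlation at least $c$ with $R$ of the $f_P$, the Cauchy--Schwarz inequality now gives $c^2R^2 \leq R+R^2s/p$. So $R \leq 2/c^2$ for large $p$. Every $(\delta,c)$-test family therefore has at least
\[ \tfrac12c^2p^{\binom{r}{s}} = N^{\binom{r}{s}/r-o(1)} \]
members as $p \to \infty$. Finally, $\binom{r}{s}/r \gg r^{s-1} \gg \log^{s-1}(1/\delta)$.
\end{proof}

\appendix

\section{A dimension lemma from additive combinatorics}

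In this appendix we prove the result used in \S\ref{freq-sec}. It is a measurable version of the following theorem.

\begin{theorem}[{\cite[Theorem 1.3]{ggmt}}]\label{pfr}
Let $A$ be a finite non-empty subset of $\Z^l$ with $|A+A| \leq K|A|$, where $K \geq 2$. Then at least $K^{-O(1)}|A|$ elements of $A$ lie in an affine subspace of dimension $O(\log K)$. The implied constants are absolute.
\end{theorem}

\begin{lemma}\label{torus}
Let $T$ be a torus, $E \subseteq T$ a Borel set, and $\nu$ a Borel map from $E$ to a finite-dimensional real vector space $V$. Let $0<\kappa\leq 1/2$. Suppose that, with probability at least $\kappa$ over uniform $x,a,b \in T$, the points $x,x+a,x+b,x+a+b$ lie in $E$ and
\[ \nu(x)+\nu(x+a+b) = \nu(x+a)+\nu(x+b). \]
Then some subspace $W \subseteq V$ of dimension $O(\log(1/\kappa))$ has $\mu_T\{x \in E : \nu(x)\in W\} \geq \kappa^{O(1)}$. The implied constants are absolute.
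\end{lemma}

\begin{proof}
Choose $y_0,y_1,y_2 \in T$ uniformly and independently, and put $\phi(t) := y_0+t_1y_1+t_2y_2$ for $t \in \Z^2$. For large $n$ consider the random set
\[ A_n := \{(t,\nu(\phi(t))) : t \in [n]^2,\ \phi(t)\in E\} \subseteq \Z^2\times V. \]
Since $T$ is a torus, $\phi$ sends each parallelogram with linearly independent sides to a uniformly random parallelogram in $T$. There are at least $n^6/4$ such labelled parallelograms in $[n]^2$. So the number of additive quadruples in $A_n$ has mean at least $\kappa n^6/4$. It never exceeds $n^6$, so it is at least $\kappa n^6/8$ with probability at least $\kappa/8$.

Let $\sigma$ be the pushforward of $\mu_T|_E$ under $\nu$, and let $\sigma_n$ be the measure on $V$ which places mass $n^{-2}$ at $w$ for each $(t,w) \in A_n$. The points $\phi(t)$ are uniform and pairwise independent. By Chebyshev's inequality, $\sigma_n \to \sigma$ weakly in probability. We may therefore fix an outcome for each large $n$ so that $A_n$ has at least $\kappa n^6/8$ additive quadruples and $\sigma_n \to \sigma$ weakly.

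By the Balog--Szemer\'edi--Gowers theorem \cite{gowers-4,tao-vu}, $A_n$ has a subset of size at least $\kappa^{O(1)}n^2$ with doubling constant $\kappa^{-O(1)}$. The group it generates is finitely generated and torsion-free, so Theorem \ref{pfr} applies. Projecting to $V$ gives a linear subspace $W_n$ of dimension $O(\log(1/\kappa))$ with $\sigma_n(W_n) \geq \kappa^{C}$, where $C$ is absolute.

Pass to a subsequence on which $W_n$ converges to some $W$ in a Grassmannian. Fix a norm on $V$. For each $\gamma>0$, the closed cone $\{w : \operatorname{dist}(w,W) \leq \gamma|w|\}$ contains $W_n$ for large $n$. By weak convergence it has $\sigma$-measure at least $\kappa^{C}$. Letting $\gamma \to 0$ gives $\sigma(W) \geq \kappa^{C}$.
\end{proof}

\section{Passing to linear nilsequences}\label{lift-app}

We show that each member $F(g(n)\Gamma)$ of $\Nil^s(d,M)$ is a linear nilsequence of complexity $O_M(1)$ on an $s$-step nilmanifold of dimension at most $sd+1$. The construction is a small variant of the one in \cite[Appendix C]{gtz}.

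Write $g(0) = a\gamma$, with $a$ in a fixed compact set and $\gamma \in \Gamma$. Replacing $g$ by $a^{-1}g\gamma^{-1}$ and $F$ by $F(a\,\cdot)$, we may assume that $g(0) = \id$. For $l \geq 1$, let $P_l$ be the group of maps $t \mapsto \exp(\sum_jt^jY_j)$ from $\R$ to $G$ with $Y_j \in \g_{j+l}$. Form $\tilde G := P_1\rtimes\R$ with the product
\[ (q,u)(q',u') := (q(\cdot)q'(\cdot+u),\,u+u'). \]
Shifts act trivially on $P_l/P_{l+1}$, and $[P_1,P_l] \subseteq P_{l+1}$. So $\tilde G \supseteq P_2 \supseteq \dots \supseteq P_{s+1} = \{\id\}$ is a central series. Thus $\tilde G$ has step at most $s$ and dimension at most $sd+1$.

The maps in $P_1$ sending $\Z$ into $\Gamma$ form a lattice $P_\Gamma$ by \cite[Lemma C.1]{gtz}, so $\tilde\Gamma := P_\Gamma\rtimes\Z$ is a lattice in $\tilde G$. The Lipschitz function $qP_\Gamma \mapsto F(q(0)\Gamma)$ on the closed submanifold $P_1/P_\Gamma$ extends to a $1$-bounded function $\tilde F$ on $\tilde G/\tilde\Gamma$ of Lipschitz norm $O_M(1)$. The element $\tilde g := (g(\cdot)^{-1}g(\cdot+1),1)$ lies in $\tilde G$, and $\tilde g^n = (g(\cdot)^{-1}g(\cdot+n),n)$. Hence $\tilde F(\tilde g^n\tilde\Gamma) = F(g(n)\Gamma)$ for all $n$.

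\end{document}
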